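\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\bL{\mathbb{L}}
\newcommand\cC{\mathcal{C}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cT{\mathcal{T}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Parabolic estimates with no upper bound on the coefficients]
{The De Giorgi--Nash theorem and basic Schauder and Sobolev estimates
with no upper bound on the coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

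\begin{abstract}
We prove the De Giorgi--Nash theorem for elliptic and parabolic equations
whose coefficient matrix dominates the identity and belongs to BMO in the
space variable. The matrix, and the ratio of its eigenvalues, may be
unbounded in every ball. The H\"older exponent depends only on the
dimension and the BMO seminorm, and the theorem fails if the mean
oscillation is allowed to grow at any rate. We also obtain Schauder,
Calder\'on--Zygmund, and Meyers estimates with constants that depend on
the oscillation of the matrix and not on its size. Krylov and Priola
found such independence of the size for coefficients depending only on
time, by using the Poisson process. Our proofs are analytic.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to remove the upper bound on the matrix
$a=a(t,x)$ from the basic regularity theory of the scalar equations
$$
\partial_t u=\Div(aDu+F),\qquad \partial_t u=a^{ij}D_{ij}u+f .
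$$
Krylov and Priola \cite{KP} showed that, if $a$ depends only on $t$ and
dominates the identity matrix, then the constants in the Schauder and
Sobolev estimates do not depend on the size of $a$ (see \cite{MMP} for
degenerate Kolmogorov operators). We show that this is the case of zero
oscillation in a general principle: once $a$ is bounded from below, only
its oscillation in $x$ matters.

The main result concerns the rough end of the theory. Suppose that
$$
a(t,x)\xi\cdot\xi\geq|\xi|^2,\qquad [a(t,\cdot)]_{BMO}\leq K,
$$
where $K$ is {\em any\/} finite number. Then weak solutions of
$\partial_tu=\Div(aDu)$ are H\"older continuous with an exponent depending
only on $K$ and the dimension. In other words, the theorem of De Giorgi
\cite{DG} and Nash \cite{Na} holds with BMO in place of $L_\infty$.

This was known in two special cases. Seregin, Silvestre, \v Sver\'ak, and
Zlato\v s \cite{SSSZ} allow the skew-symmetric part of $a$ to be in BMO,
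but keep the symmetric part bounded. If $a=w(x)I$ with scalar $w$, then
$w$ is an $A_2$ weight and the elliptic equation is covered by \cite{FKS}.
In both cases the eigenvalues of the symmetric part have bounded ratio.
For an unbounded ratio there are the Harnack inequalities of Trudinger
\cite{Tr}, Bella and Sch\"affner \cite{BS}, and Armstrong, Avelin,
De Filippis, Kuusi, and Mingione \cite{AADKM}. Their constants are
exponential in a power of an averaged ellipticity ratio (on the sharpness
of this dependence see \cite{Gu}). For a BMO matrix this ratio can be of
order $\log(1/r)$ on a ball of radius $r$, and then iterating these
inequalities does not give even continuity. To our knowledge, continuity
was not known for symmetric BMO matrices in dimensions $d\geq3$. They form
a natural scale-invariant subclass of the exponentially integrable
coefficients in De Giorgi's continuity problem, for which we refer to
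\cite{OZ}, where the planar case is treated.

Section \ref{sec:sch} explains the mechanism in the simplest situation,
that of Schauder estimates. In Section \ref{sec:main} we state the main
results and give examples. Besides the H\"older estimates, Theorems
\ref{thm:nash} and \ref{thm:local}, these results include Sobolev
estimates, Theorem \ref{thm:Lp}. The latter hold for any $p\in(1,\infty)$
if $K\leq\varepsilon(d,p)$, and for any $K$ if $p$ is close to $2$. For
bounded coefficients, with constants depending on the bound, such
estimates go back to \cite{CFL}, \cite{Kr}, and \cite{Me}. For elliptic
equations and systems with unbounded BMO coefficients and $p$ close to $2$
they were obtained in \cite{CMP} and \cite{St}.

Section \ref{sec:smooth} is the core of the paper and proves the H\"older
estimate for smooth coefficients. Smoothness is removed in Section
\ref{sec:rough}. Section \ref{sec:Lp} contains the proof of the Sobolev
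estimates, and Section \ref{sec:ext} says what is left open.

The difficulty is that no estimate in a fixed ball or cylinder is
independent of the size of $a$, even for constant $a$ (Example
\ref{ex:ball}). Thus the usual cut-off functions cannot be used, while
the random shifts of \cite{KP} require the large part of $a$ to be
independent of $x$. We follow the outline of Nash's proof \cite{Na}: an
$L_2$ bound, a moment bound, and an overlap estimate for fundamental
solutions. The new point is to carry out every step {\em relative to
positive solutions of the equation with mollified coefficients}. These
solutions spread out as fast as the true ones, and the large part of $a$
cancels. The tools are classical: Bernstein's method, Moser's logarithmic
estimate \cite{Mo}, and the relative entropy of solutions of two
Fokker--Planck equations (cf.\ \cite{BRS}). The Sobolev estimates rest on
the duality argument of Fefferman and Stein \cite{FS}, with an ergodic
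maximal function in place of the Hardy--Littlewood one.

Throughout, $T\in(0,\infty)$, $Du$ is the gradient in $x\in\bR^d$, $a^*$
is the transpose of $a$, and repeated coordinate indices are summed. By
$B_r(x)$ we denote open balls, $B_r=B_r(0)$, and cubes have edges parallel
to the axes. We write $\|\cdot\|_p$ for the norm in $L_p(\bR^d)$ and put
$\bL_p=L_p((0,T)\times\bR^d)$,
$$
[g]_\alpha=\sup_{x\neq y}\frac{|g(x)-g(y)|}{|x-y|^\alpha},\qquad
[g]_{BMO}=\sup_Q\frac1{|Q|^2}\int_Q\int_Q|g(x)-g(y)|\,dxdy,
$$
where $Q$ runs over all cubes and matrices carry the Euclidean norm. The
set of smooth functions on $[0,T]\times\bR^d$ that vanish for $t=0$ and
for large $|x|$ is denoted by $\cC_T$. Constants denoted by $N$ never
depend on the size of $a$. Those denoted by $C$ may. An integral with no
indicated domain is taken over $\bR^d$.

\section{Schauder estimates}\label{sec:sch}

On a small piece of the frequency space the Laplacian is almost a
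constant. This allows us to trade half of the lower bound on $a$ for a
zeroth-order term. For the rest of the operator we then need only the
maximum principle.

Let $\gamma\in(0,1/8)$. By cutting a Littlewood--Paley function into
pieces we find points $\xi_1,\dots,\xi_n$ with $1/2\leq|\xi_k|\leq2$ and
functions $\varphi_k\in C_0^\infty(B_\gamma(\xi_k))$ such that
$$
\sum_{j\in\bZ}\sum_{k=1}^n\varphi_k(2^{-j}\xi)=1,\qquad\xi\ne0 .
$$
Let $P_{jk}$ be the Fourier multiplier in $x$ with symbol
$\varphi_k(2^{-j}\xi)$, and let $\lambda_{jk}=4^j|\xi_k|^2/2$. The sums
$\sum_kP_{jk}$ are the usual dyadic blocks. By $\cM$ we denote the
Hardy--Littlewood maximal operator in $x$.

\begin{lemma}\label{lem:freq}
If $g$ is a Schwartz function and $v=P_{jk}g$, then
$$
|\lambda_{jk}v+\tfrac12\Delta v|\leq N(d)\gamma\lambda_{jk}\cM v .
$$
\end{lemma}

Proof. By scaling we may take $j=0$. Fix $\chi\in C_0^\infty(B_2)$ equal
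to one on $B_1$. Then $v+(2\lambda_{0k})^{-1}\Delta v$ is obtained from
$v$ by the multiplier
$m(\xi)=(1-|\xi|^2/|\xi_k|^2)\chi((\xi-\xi_k)/\gamma)$. We have
$$
m(\xi_k+\gamma z)=-\gamma|\xi_k|^{-2}(2\xi_k\cdot z+\gamma|z|^2)\chi(z).
$$
Hence the kernel of $m$ is bounded in absolute value by
$N(d)\gamma\cdot\gamma^d(1+\gamma|x|)^{-d-1}$, which is a radially
decreasing function with integral $N(d)\gamma$. \qed

\begin{theorem}\label{thm:sch}
Let $\alpha\in(0,1)$. Let $a$ be a Borel symmetric matrix-valued function
such that $a(t,0)$ is bounded, $a\geq I$, and $[a(t,\cdot)]_\alpha\leq K$
for all $t$. Then for $u\in\cC_T$ and $f=\partial_tu-a^{ij}D_{ij}u$,
$$
\sup_{t}[D^2u(t)]_\alpha\leq N(d,\alpha)
\Big(\sup_t[f(t)]_\alpha+K^{1+2/\alpha}T\sup|f|\Big).
$$
\end{theorem}

Proof. Write $P=P_{jk}$, $\lambda=\lambda_{jk}$, $v=Pu$, and $c=a-I/2$.
Then
$$
\partial_tv-c^{il}D_{il}v+\lambda v=(\lambda v+\tfrac12\Delta v)+Pf
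+\big(P(a^{il}D_{il}u)-a^{il}PD_{il}u\big).
$$
The kernel of $P$ is a Schwartz function with mean zero, rescaled by
$2^{-j}$. So the last two terms are bounded by
$N(d,\alpha,\gamma)2^{-j\alpha}H$, where
$H=\sup_t[f(t)]_\alpha+K\sup|D^2u|$. The maximum principle, applied to the
real parts of $e^{i\theta}v$, and Lemma \ref{lem:freq} give
$$
\lambda\sup|v|\leq N(d)\gamma\lambda\sup|v|+N(d,\alpha,\gamma)2^{-j\alpha}H.
$$
Fix $\gamma$ with $N(d)\gamma\leq1/2$. Then
$|\sum_kP_{jk}u|\leq N2^{-j(2+\alpha)}H$, and the Littlewood--Paley
description of H\"older spaces yields $[D^2u(t)]_\alpha\leq NH$. It
remains to use the interpolation inequality
$$
\|D^2u(t)\|_\infty\leq
N[D^2u(t)]_\alpha^{2/(2+\alpha)}\|u(t)\|_\infty^{\alpha/(2+\alpha)},
$$
Young's inequality, and the bound $|u|\leq T\sup|f|$. \qed

\section{General setting. Main results}\label{sec:main}

Fix $K\in[0,\infty)$. From now on $a$ is a Borel function on $\bR^{d+1}$
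with values in the real, not necessarily symmetric, $d\times d$ matrices.

\begin{assumption}\label{ass}
(i) For all $t\in\bR$ and $x,\xi\in\bR^d$,
$$
a(t,x)\xi\cdot\xi\geq|\xi|^2,\qquad [a(t,\cdot)]_{BMO}\leq K .
$$

(ii) The function $t\mapsto\int_{B_1}|a(t,x)|\,dx$ is bounded.
\end{assumption}

Condition (ii) is qualitative: the bound in it affects neither the
exponents nor the constants $N$ below. The assumption is preserved, with
the same $K$, by translations, time reversal, transposition, and the
scaling $a(r^2t,rx)$.

Let $a_Q$ be the mean of $a(t,\cdot)$ over $Q$. By the John--Nirenberg
inequality, for $q<\infty$ and cubes $Q\subset Q'$,
\begin{equation}\label{JN}
\Big(\frac1{|Q|}\int_Q|a-a_{Q'}|^q\,dx\Big)^{1/q}
\leq N(d,q)K\Big(1+\log\frac{|Q'|}{|Q|}\Big).
\end{equation}
In particular, the $L_q$-norm of $a(t,\cdot)$ over the unit cube centered
at $x$ is at most $C\log(2+|x|)$. We will also use the fact that, for a
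cube or a ball $G$,
\begin{equation}\label{GN}
\int_Gg^2v^2\,dx\leq N\|g\|^2_{L_{2d}(G)}\|v\|_{L_2(G)}\|v\|_{W^1_2(G)},
\end{equation}
where $N$ depends only on $d$ and a lower bound for the diameter of $G$.
This follows from H\"older's inequality and the embedding
$W^1_1\subset L_{d/(d-1)}$ applied to $v^2$.

Let $G\subset\bR^d$ be open and let $F$ be square integrable. We call $u$
a {\em solution\/} of
\begin{equation}\label{eq}
\partial_tu=\Div(aDu+F)
\end{equation}
in $[S,T]\times G$ if the following holds. For every $G'\Subset G$ we have
$u,Du\in L_2((S,T)\times G')$ and $u(t)\in L_2(G')$ for all $t\in[S,T]$.
For all such $t$ and all $\phi\in C_0^\infty(G)$,
\begin{equation}\label{weak}
\int u(t)\phi\,dx=\int u(S)\phi\,dx-\int_S^t\!\int(aDu+F)\cdot D\phi\,dxds.
\end{equation}
A solution in $[0,T]\times\bR^d$ has {\em finite energy\/} if
$u(0)\in L_2(\bR^d)$ and $u,Du\in\bL_2$. Functions are identified with
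their continuous versions. Assumption \ref{ass} is in force in the three
theorems of this section.

\begin{theorem}\label{thm:nash}
There is $\alpha=\alpha(d,K)\in(0,1)$ such that every bounded solution of
$\partial_tu=\Div(aDu)$ in $[0,T]\times\bR^d$ satisfies
\begin{equation}\label{nash}
[u(t)]_\alpha\leq3t^{-\alpha/2}\|u(0)\|_\infty,\qquad t\in(0,T].
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:local}
Let $0<\beta<\alpha(d,K)$. Every solution of $\partial_tu=\Div(aDu)$ in
$[S,T]\times G$ is locally H\"older continuous in $(S,T]\times G$, with
exponent $\beta$ in $x$ and exponent $\beta/(2d+4)$ in $t$.
\end{theorem}

The proofs occupy Sections \ref{sec:smooth} and \ref{sec:rough}.

\begin{corollary}\label{cor}
Let $G$ be an open cube or $\bR^d$. Let $a=a(x)$ be given on $G$, satisfy
$a\xi\cdot\xi\geq|\xi|^2$, and have BMO seminorm at most $K$ over the
cubes contained in $G$. If $u\in W^1_{2,\rm loc}(G)$ and $\Div(aDu)=0$ in
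the sense of distributions, then $u$ is locally H\"older continuous with
an exponent depending only on $d$ and $K$. If $G=\bR^d$ and $u$ is
bounded, then $u$ is constant.
\end{corollary}

Proof. If $G$ is a cube, extend each entry of $a$ to $\bR^d$ by repeated
even reflections. This keeps the set of values of $a$ and multiplies $K$
by at most $N(d)$. Now apply Theorem \ref{thm:local}. For the last
assertion let $t\to\infty$ in \eqref{nash}. \qed

\medskip
We will see in Lemma \ref{lem:cauchy} that \eqref{eq} has a unique finite
energy solution for any $u(0)\in L_2(\bR^d)$ and $F\in\bL_2$.

\begin{theorem}\label{thm:Lp}
Let $p\in(1,\infty)$. There are positive constants $\varepsilon(d,p)$,
$N(d,p)$, and $c(d)$ with the following properties.

{\rm(i)} If $K\leq\varepsilon(d,p)$ and $F\in\bL_2\cap\bL_p$, then the
finite energy solution of \eqref{eq} with $u(0)=0$ satisfies
\begin{equation}\label{Lp}
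\|Du\|_{\bL_p}\leq N(d,p)\|F\|_{\bL_p}.
\end{equation}

{\rm(ii)} For any $K$, estimate \eqref{Lp} holds with constant $3$
provided that $|1/p-1/2|\leq c(d)/(1+K)$.

{\rm(iii)} If $K\leq\varepsilon(d,p)$, then for all $u\in\cC_T$
$$
\|D^2u\|_{\bL_p}\leq N(d,p)\|\partial_tu-a^{ij}D_{ij}u\|_{\bL_p}.
$$
\end{theorem}

The proof is given in Section \ref{sec:Lp}.

\begin{remark}
Estimate \eqref{Lp} implies its elliptic version with the same constant.
Indeed, let $a$ and $F\in L_2\cap L_p$ be independent of $t$, and let
$v\in W^1_2(\bR^d)$ solve $\Div(aDv+F)=0$. For $u$ as in (i), inequality
\eqref{energy} below gives $\|Du-Dv\|_{\bL_2}\leq\|v\|_2$. Thus the
averages $T^{-1}\int_0^TDu\,dt$ tend to $Dv$ in $L_2$ as $T\to\infty$,
and their $L_p$-norms are at most $N\|F\|_p$.
\end{remark}

\begin{example}
Let $d\geq2$, let $\{x_n\}$ be dense in $\bR^d$, let $l_n$ be unit vectors
lying in one hyperplane, and let $c_n>0$ be summable. Take bounded Borel
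nonnegative matrices $A(t)$ and $a_0(t,x)$, and put
$$
a(t,x)=I+A(t)+a_0(t,x)+\sum_nc_n\log_+(1/|x-x_n|)\,l_nl_n^*,
$$
dropping the series on the null set where it diverges. Assumption
\ref{ass} holds with $K$ independent of $A$, and the ratio of the
eigenvalues of $a$ is unbounded in every ball.
\end{example}

\begin{example}\label{ex:ball}
The functions $u=e^{x^1}\cos(nx^2)$ are bounded in $B_1$ uniformly in $n$
and solve $n^2D_{11}u+D_{22}u=0$, for which $K=0$. They are not
equicontinuous. Hence the local H\"older {\em constants\/} in Theorem
\ref{thm:local} must depend on the size of $a$, although the exponent and
the global estimate \eqref{nash} do not.
\end{example}

\begin{example}\label{ex:sharp}
Boundedness of the mean oscillation cannot be relaxed. We use a variant of
the radial example of \cite{Me}. Let $d=2$, let $(r,\phi)$ be polar
coordinates, and put $s=\log(1/r)$. Take a smooth $g\geq2$ on $[0,\infty)$
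with $0\leq g'\leq1$ and $g(\infty)=\infty$, and set
$$
L=\frac{g^2}{1+g'},\qquad
f(s)=\frac1{g(s)}\exp\Big(-\int_0^s\frac{d\sigma}{g(\sigma)}\Big).
$$
Let $a=I+(L(s)-1)xx^*/|x|^2$ in $B_1\setminus\{0\}$ and $a=I$ elsewhere,
so that $a\geq I$. We have $Lf'=-gf$ and $(Lf')'=f$. Therefore
$u=f(s)\cos\phi$ solves $\Div(aDu)=0$ in $B_1\setminus\{0\}$. Also
$\int_0^\infty(L(f')^2+f^2)\,ds=g(0)f^2(0)$, and the flux $gf$ tends to
zero as $s\to\infty$. So $u\in W^1_2(B_1)$ is a solution in all of $B_1$.
Since $f'/f\to0$, it is not H\"older continuous at the origin with any
exponent.

The mean of $|a|$ over a square of side $r<1/2$ is at most
$Ng^2(\log(1/r))$. Thus the mean oscillation of $a$ grows as slowly as we
please. For $g=(4+s)^{1/2}$ the function $L$ is Lipschitz in $s$, so that
both eigenvalues of $a$ are in BMO. It is therefore the matrix itself, and
not just its eigenvalues, that has to be in BMO.
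\end{example}

\section{Proof of Theorem \protect\ref{thm:nash} for smooth coefficients}
\label{sec:smooth}

Call $a$ {\em regular\/} if it is smooth and bounded together with all its
derivatives. In this section $a$ is regular and satisfies Assumption
\ref{ass}, and the constants $N$ depend only on $d$ and $K$.

We use the classical theory of the Cauchy problem (see \cite{LSU}). Smooth
data with bounded derivatives give solutions of the same kind. The
evolution preserves positivity and integrals, and it is a contraction in
$L_1$ and $L_\infty$. For data in $C_0^\infty$, the solution and its
derivatives have Gaussian decay in $x$ on bounded time intervals. By a
{\em density\/} we mean a solution of
$$
\partial_t\rho=\Div(aD\rho),\quad t\geq0,\qquad
0\leq\rho(0)\in C_0^\infty(\bR^d),\quad\int\rho(0)\,dx=1 .
$$

Fix a nonnegative $\omega\in C_0^\infty(B_1)$ with unit integral. Let
$g^{(\varepsilon)}$ be the convolution in $x$ of $g$ with
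$\omega_\varepsilon=\varepsilon^{-d}\omega(\cdot/\varepsilon)$, and put
$$
\bar a=a^{(1)},\qquad b=a-\bar a .
$$
Then $\bar a\xi\cdot\xi\geq|\xi|^2$. By \eqref{JN}, for every cube $Q$ of
side $r\leq1$,
\begin{equation}\label{b}
|D\bar a|+|D^2\bar a|\leq N,\qquad
\Big(\frac1{|Q|}\int_Q|b|^{2d}\,dx\Big)^{1/(2d)}\leq N(1+\log(1/r)).
\end{equation}
No bound on $\bar a$ itself is available.

\begin{lemma}\label{lem:bern}
There is $\tau=\tau(d,K)\in(0,1]$ with the following property. Let
$\kappa\in\{0,1\}$, and let $v$ be a smooth solution of
$$
\partial_tv=\Div(\bar aDv)+\kappa\,\bar aDv\cdot Dv
$$
on $[s,s']\times\bR^d$, where $s'\leq s+\tau$. Assume that $Dv$, $D^2v$,
$D^3v$ are bounded and $|Dv(s)|\leq1$. Then $|Dv|\leq2$.
\end{lemma}

Proof. Let $z=|Dv|^2$ and
$e^j=D_i\bar a^{ij}+\kappa(\bar a^{ij}+\bar a^{ji})D_iv$. Differentiating
the equation, we get
\begin{multline*}
\partial_tz-\bar a^{ij}D_{ij}z-e^jD_jz=-2\bar a^{ij}D_{ik}vD_{jk}v\\
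+2D_kv\big(D_k\bar a^{ij}D_{ij}v+D_{ik}\bar a^{ij}D_jv
+\kappa D_k\bar a^{ij}D_ivD_jv\big).
\end{multline*}
The first term on the right is at most $-2|D^2v|^2$. By \eqref{b} and
Young's inequality, the whole right-hand side is at most $N(z+z^{3/2})$.
The comparison principle gives $z\leq y(t)$, where $y'=N(y+y^{3/2})$ and
$y(s)=1$. Choose $\tau$ so that $y(s+\tau)\leq4$. \qed

\medskip
We now introduce our substitute for cut-off functions. Let $\eta$ be the
probability density proportional to $\exp(-(1+|x|^2)^{1/2})$. For a
probability measure $\mu$ put $\zeta_0=\eta*\mu$. Then
$|D\zeta_0|\leq\zeta_0$ and $|D^k\zeta_0|\leq N(d,k)\zeta_0$. By the
{\em weight starting from $\zeta_0$ at time $s$\/} we mean the solution of
$$
\partial_t\zeta=\Div(\bar aD\zeta),\quad t\in[s,s+\tau],\qquad
\zeta(s)=\zeta_0 .
$$
The ratio $\zeta/\zeta_0$ solves a parabolic equation with regular
coefficients and initial value one. So it has bounded derivatives and lies
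between two positive constants. Therefore Lemma \ref{lem:bern} with
$\kappa=1$ applies to $\log\zeta$, and
\begin{equation}\label{zeta}
|D\zeta|\leq2\zeta,\qquad\int\zeta(t)\,dx=1 .
\end{equation}
In particular, $\zeta(t,x)\leq e^{2|x-y|}\zeta(t,y)$.

\begin{lemma}\label{lem:ent}
Let $\rho$ be a density, $\zeta$ a weight, and $h=\rho/\zeta$. For any
smooth convex function $\Phi$ on $[0,\infty)$,
$$
\frac d{dt}\int\Phi(h)\zeta\,dx+\frac12\int\Phi''(h)|Dh|^2\zeta\,dx
\leq2\int\Phi''(h)h^2|b|^2\zeta\,dx .
$$
\end{lemma}

Proof. Since $\zeta\geq C^{-1}e^{-|x|}$, the function $h$ and its
derivatives are bounded, and we may integrate by parts. We have
$$
\partial_t(\Phi(h)\zeta)=\Phi'(h)\partial_t\rho
+(\Phi(h)-h\Phi'(h))\partial_t\zeta
$$
and $D\rho=\zeta Dh+hD\zeta$. Hence
\begin{align*}
\frac d{dt}\int\Phi(h)\zeta\,dx
&=-\int\Phi''(h)Dh\cdot(aD\rho-h\bar aD\zeta)\,dx\\
&=-\int\Phi''(h)Dh\cdot(\zeta aDh+hbD\zeta)\,dx .
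\end{align*}
Now use $aDh\cdot Dh\geq|Dh|^2$, \eqref{zeta}, and
$2h|b||Dh|\leq\frac12|Dh|^2+2h^2|b|^2$. \qed

\medskip
A density may be spread over a huge region, so we measure it cube by cube.
Let $\cQ$ be the family of the cubes $z+[0,1)^d$, $z\in\bZ^d$, and put
$$
\|g\|_\circ=\sum_{Q\in\cQ}\|g\|_{L_2(Q)} .
$$

\begin{lemma}\label{lem:amal}
Every density satisfies
\begin{equation}\label{amal}
\|\rho(t)\|_\circ\leq Nt^{-d/4}\quad(0<t\leq2\tau),\qquad
\int_0^\tau\!\int|b||D\rho|\,dxdt\leq N .
\end{equation}
\end{lemma}

Proof. Put $A(t)=\|\rho(t)\|_\circ$. This function is positive and locally
bounded. We first show that, for every $s\geq0$,
\begin{equation}\label{amal1}
\sup_{t\in[s,s+\tau]}A^2(t)+\int_s^{s+\tau}\|D\rho(t)\|_\circ^2\,dt
\leq NA^2(s).
\end{equation}
Let $\mu$ give mass $\|\rho(s)\|_{L_2(Q)}/A(s)$ to the center of each
$Q\in\cQ$. Let $\zeta$ be the weight starting from $\eta*\mu$ at time $s$,
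and let $h=\rho/\zeta$. On $Q$ we have
$N\zeta(s)\geq\|\rho(s)\|_{L_2(Q)}/A(s)$. Therefore
$\int h^2\zeta\,dx\leq NA^2(s)$ at time $s$.

By \eqref{GN}, \eqref{b}, and \eqref{zeta}, applied on each $Q\in\cQ$,
$$
4\int h^2|b|^2\zeta\,dx\leq\frac12\int|Dh|^2\zeta\,dx+N\int h^2\zeta\,dx.
$$
Lemma \ref{lem:ent} with $\Phi(h)=h^2$ and Gronwall's inequality now give
$$
\sup_{[s,s+\tau]}\int h^2\zeta\,dx
+\int_s^{s+\tau}\!\int|Dh|^2\zeta\,dxdt\leq NA^2(s).
$$
By \eqref{zeta} and the Cauchy--Schwarz inequality,
$\|g\|_\circ^2\leq N\int|g|^2\zeta^{-1}dx$ for any $g$. Since
$\rho^2/\zeta=h^2\zeta$ and $|D\rho|^2/\zeta\leq2|Dh|^2\zeta+8h^2\zeta$,
we obtain \eqref{amal1}.

Next let $\varepsilon\in(0,1]$. Splitting $Q\in\cQ$ into cubes of side
comparable to $\varepsilon$ and using Poincar\'e's inequality, we see that
$$
\|g\|_{L_2(Q)}\leq N\varepsilon\|Dg\|_{L_2(Q)}
+N\varepsilon^{-d/2}\|g\|_{L_1(Q)} .
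$$
Thus $A(t)\leq N\varepsilon\|D\rho(t)\|_\circ+N\varepsilon^{-d/2}$. For
$0<s\leq\tau$, using \eqref{amal1} twice, we get
$$
A(2s)\leq\frac Ns\int_s^{2s}A(t)\,dt
\leq N\varepsilon s^{-1/2}A(s)+N\varepsilon^{-d/2}.
$$
Take for $\varepsilon$ a small multiple of $s^{1/2}$. Then
$(2s)^{d/4}A(2s)\leq\frac12s^{d/4}A(s)+N$. The supremum of $t^{d/4}A(t)$
over $(0,2\tau]$ is finite, so the first estimate in \eqref{amal} follows.

Together with \eqref{amal1} it shows that
$\int_\tau^{2\tau}\|D\rho\|_\circ\,dt\leq N$. For $r\leq1$ we apply this
to $\rho_r(t,x)=r^d\rho(r^2t,rx)$, which is a density for $a(r^2t,rx)$. In
view of \eqref{b},
\begin{align*}
\int_{\tau r^2}^{2\tau r^2}\!\int|b||D\rho|\,dxdt
&=r\int_\tau^{2\tau}\!\int|b(r^2t,rx)||D\rho_r(t,x)|\,dxdt\\
&\leq Nr(1+\log(1/r)).
\end{align*}
Summing over $r=2^{-k/2}$, $k=1,2,\dots$, gives the second estimate. \qed

\medskip
In the next two lemmas $\zeta$ is the weight starting from $\eta$ at time
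zero, $\rho$ is any density such that $\rho(0)$ is supported in $B_1$, and
$h=\rho/\zeta$. The moments of $\rho$ admit no bound independent of the
size of $a$. Instead, we bound the transport distance from $\rho$ to
$\zeta$.

\begin{lemma}\label{lem:trans}
There is $N_1=N_1(d,K)\geq1$ such that, for all $t\in[0,\tau]$ and all
bounded $\phi$ with Lipschitz constant at most one,
$$
\Big|\int\phi\,(\rho(t)-\zeta(t))\,dx\Big|\leq N_1 .
$$
\end{lemma}

Proof. We may assume that $\phi$ is smooth with bounded derivatives. Let
$\psi$ solve $-\partial_s\psi=\Div(\bar a^*D\psi)$ on $[0,t]$ with
$\psi(t)=\phi$. Lemma \ref{lem:bern} with $\kappa=0$, applied to
$a^*(t-s,x)$, gives $|D\psi|\leq2$. The integral $\int\psi\zeta\,dx$ does
not depend on $s$, and
$$
\frac d{ds}\int\psi\rho\,dx=-\int bD\rho\cdot D\psi\,dx .
$$
Since $\rho(0)$ and $\eta$ have equal integrals, the quantity to be
estimated is at most
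$$
2\int|x|(\rho(0)+\eta)\,dx+2\int_0^\tau\!\int|b||D\rho|\,dxds .
$$
It remains to use \eqref{amal}. \qed

\medskip
The weight $\zeta$ satisfies no Poincar\'e inequality with a controlled
constant. Lemma \ref{lem:trans} allows us to manage with the Poincar\'e
inequality on cubes of a fixed size.

\begin{lemma}\label{lem:pos}
There is $\delta=\delta(d,K)\in(0,1)$ such that
$$
\frac2\tau\int_{\tau/2}^\tau\int_{\{h(t)<\delta\}}\zeta\,dxdt\leq\frac13 .
$$
\end{lemma}

Proof. Fix $t\in[\tau/2,\tau]$ and put $R=40N_1$. For $Q\in\cQ$ let
$\hat Q$ be the concentric cube of side $1+2R$, and let
$m_Q=\int_Q\zeta\,dx$. Then $\sum_Qm_Q=1$ and
$N^{-1}m_Q\leq\zeta\leq Nm_Q$ on $\hat Q$. We discard two families of
cubes.

The first consists of those $Q$ for which
$\int_{\hat Q}\rho\,dx\leq m_Q/40$. Let $E$ be their union. Lemma
\ref{lem:trans} with $\phi=(R-\dist(x,E))_+$ gives
$$
R\int_E\zeta\,dx\leq\int\phi\rho\,dx+N_1
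\leq R\sum_{Q\subset E}\int_{\hat Q}\rho\,dx+N_1\leq\frac R{20}.
$$
The second family consists of those $Q$ for which
$\|\rho\|_{L_2(\hat Q)}>Mm_Q$. By \eqref{amal} we have
$\sum_Q\|\rho\|_{L_2(\hat Q)}\leq N$. So we can fix $M=M(d,K)$ such that
the sum of $m_Q$ over this family is also at most $1/20$.

Let $Q$ be one of the remaining cubes, and let $\Gamma$ be the subset of
$\hat Q$ on which $\rho\geq m_Q/(80|\hat Q|)$. Then
$$
m_Q/80\leq\int_\Gamma\rho\,dx\leq|\Gamma|^{1/2}Mm_Q .
$$
Thus $|\Gamma|\geq(80M)^{-2}$, and on $\Gamma$ we have $h\geq c_0$ with
some $c_0=c_0(d,K)\in(0,1)$. Let $\delta<c_0/2$. The function
$\log_+(c_0/(h+\delta))$ vanishes on $\Gamma$ and is at least
$\log(c_0/(2\delta))$ where $h<\delta$. Poincar\'e's inequality on
$\hat Q$ yields
$$
\log^2\frac{c_0}{2\delta}\int_{Q\cap\{h<\delta\}}\zeta\,dx
\leq N\int_{\hat Q}\frac{|Dh|^2}{(h+\delta)^2}\,\zeta\,dx .
$$
The cubes $\hat Q$ have bounded overlap, so that
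\begin{equation}\label{pos1}
\int_{\{h(t)<\delta\}}\zeta\,dx\leq\frac1{10}
+N\Big(\log\frac{c_0}{2\delta}\Big)^{-2}
\int\frac{|Dh|^2}{(h+\delta)^2}\,\zeta\,dx .
\end{equation}

Now take $\Phi(h)=-\log(h+\delta)$ in Lemma \ref{lem:ent}. We have
$\Phi''(h)h^2\leq1$, and $\int|b|^2\zeta\,dx\leq N$ by \eqref{b} and
\eqref{zeta}. Furthermore,
$$
-\log(1+\delta)\leq\int\Phi(h)\zeta\,dx\leq\log(1/\delta),
$$
where the lower bound is Jensen's inequality. Therefore,
$$
\int_0^\tau\!\int\frac{|Dh|^2}{(h+\delta)^2}\,\zeta\,dxdt
\leq N+2\log(1/\delta).
$$
Average \eqref{pos1} over $t$ and take $\delta$ small enough. \qed

\begin{lemma}\label{lem:smooth}
There is $\alpha=\alpha(d,K)\in(0,1)$ such that \eqref{nash} holds for
every solution of $\partial_tu=\Div(aDu)$ that is smooth and bounded
together with its derivatives. If also $u(0)\in L_2(\bR^d)$, then
\begin{equation}\label{nash2}
[u(t)]_\alpha\leq Nt^{-\alpha/2-d/4}\|u(0)\|_2 .
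\end{equation}
\end{lemma}

Proof. We may assume that $u$ is defined for all $t\geq0$. Let $\rho$ and
$\rho'$ be densities for the matrix $a^*(\tau-t,x)$ with initial values
supported in $B_1$. Integration by parts shows that
\begin{equation}\label{dual}
\int u(\tau)\rho(0)\,dx=\int u(0)\rho(\tau)\,dx,
\end{equation}
and the same holds for $\rho'$.

Lemmas \ref{lem:trans} and \ref{lem:pos} apply to $\rho$ and $\rho'$ with
the same weight $\zeta$. By Lemma \ref{lem:pos}, there is $t\leq\tau$ such
that $\min(\rho,\rho')\geq\delta\zeta$ on a set carrying at least one
third of the mass of $\zeta(t)$. Since the evolution is a contraction in
$L_1$,
\begin{equation}\label{overlap}
\int(\rho(\tau)-\rho'(\tau))_+\,dx
\leq\int(\rho(t)-\rho'(t))_+\,dx\leq1-\delta/3 .
\end{equation}

Put $R=12N_1/\delta$ and let $\alpha\in(0,1)$. Given a bounded $g$ with
$[g]_\alpha\leq1$, define
$$
\phi(x)=\inf_y\big(g(y)+R^{\alpha-1}|x-y|\big).
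$$
This function is bounded, has Lipschitz constant at most $R^{\alpha-1}$,
and satisfies $0\leq g-\phi\leq R^\alpha$. By \eqref{overlap} and Lemma
\ref{lem:trans},
$$
\int g\,(\rho(\tau)-\rho'(\tau))\,dx
\leq(1-\delta/3)R^\alpha+2N_1R^{\alpha-1}=(1-\delta/6)R^\alpha .
$$
We use this in \eqref{dual} and let $\rho(0)$ and $\rho'(0)$ tend to point
masses. We obtain
$$
|u(\tau,x)-u(\tau,y)|\leq(1-\delta/6)R^\alpha[u(0)]_\alpha,\qquad
x,y\in B_1 .
$$
By translation and scaling, if $r=|x-y|$ and $\tau r^2\leq t$, then
\begin{equation}\label{step}
|u(t,x)-u(t,y)|\leq(1-\delta/6)R^\alpha r^\alpha[u(t-\tau r^2)]_\alpha .
\end{equation}

Fix $\alpha$ so small that $\theta:=(1-\delta/6)(\sqrt2R)^\alpha<1$. Let
$H=\sup_{t\leq T}t^{\alpha/2}[u(t)]_\alpha$, which is finite. Consider the
ratio $t^{\alpha/2}|u(t,x)-u(t,y)|/r^\alpha$. If $\tau r^2\leq t/2$, it is
at most $\theta H$ by \eqref{step}. Otherwise it is at most
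$2(2\tau)^{\alpha/2}\|u(0)\|_\infty\leq3\|u(0)\|_\infty$. Thus
$H\leq\max(\theta H,3\|u(0)\|_\infty)$, and \eqref{nash} follows.

Finally, \eqref{dual} holds for any density, and
$\|\rho(\tau)\|_2\leq\|\rho(\tau)\|_\circ\leq N$. Hence
$\|u(\tau)\|_\infty\leq N\|u(0)\|_2$ and, by scaling,
$\|u(t/2)\|_\infty\leq Nt^{-d/4}\|u(0)\|_2$. Applying \eqref{nash} on
$[t/2,t]$ gives \eqref{nash2}. \qed

\section{Proof of Theorems \protect\ref{thm:nash} and
\protect\ref{thm:local}}\label{sec:rough}

Now $a$ only satisfies Assumption \ref{ass}. Our definition of solution
does not require $aDu\cdot Du$ to be integrable, so the energy inequality
needs a proof.

\begin{lemma}\label{lem:en}
Let $u$ solve $\partial_tu=\Div(aDu)$ in $[S,T]\times G$, and let
$\chi\in C_0^\infty(G)$. Then for $t\in[S,T]$
$$
\|\chi u(t)\|_2^2+\int_S^t\|\chi Du\|_2^2\,ds
\leq\|\chi u(S)\|_2^2+4\int_S^t\!\int|a|^2|D\chi|^2u^2\,dxds .
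$$
\end{lemma}

Proof. For small $\varepsilon$, near the support of $\chi$, equation
\eqref{weak} gives
$$
\partial_tu^{(\varepsilon)}
=\Div(a^{(\varepsilon)}Du^{(\varepsilon)}-J_\varepsilon),\qquad
J_\varepsilon=a^{(\varepsilon)}Du^{(\varepsilon)}-(aDu)^{(\varepsilon)} .
$$
Omitting the time variable, we can write
$$
J_\varepsilon(x)=\int\omega_\varepsilon(x-y)
\big(a^{(\varepsilon)}(x)-a(y)\big)\big(Du(y)-Du(x)\big)\,dy .
$$
By \eqref{JN} and the Cauchy--Schwarz inequality,
$$
|J_\varepsilon(x)|^2\leq N(d)K^2\int\omega_\varepsilon(x-y)
|Du(y)-Du(x)|^2\,dy .
$$
Hence $J_\varepsilon\to0$ in $L_2((S,T)\times\operatorname{supp}\chi)$.

Multiply the equation by $2\chi^2u^{(\varepsilon)}$, integrate, and use
the lower bound on $a^{(\varepsilon)}$ and Young's inequality. This gives
the asserted inequality for $u^{(\varepsilon)}$ and $a^{(\varepsilon)}$
with the additional term
$2\int_S^t\int J_\varepsilon\cdot D(\chi^2u^{(\varepsilon)})\,dxds$, which
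tends to zero. Locally, $a^{(\varepsilon)}(t)\to a(t)$ in $L_{2d}$
boundedly in $t$, and $u^{(\varepsilon)}\to u$ in $L_2((S,T),W^1_2)$. By
\eqref{GN}, it follows that
$|a^{(\varepsilon)}|u^{(\varepsilon)}\to|a|u$ in
$L_2((S,T)\times\operatorname{supp}\chi)$. So we can pass to the limit.
\qed

\begin{lemma}\label{lem:cauchy}
Let $\chi_\infty=(1+|x|^2)^{-d/2}$.

{\rm(i)} Let $z$ solve $\partial_tz=\Div(aDz)$ in $[0,T]\times\bR^d$. If
$z$ is bounded, then $\chi_\infty z,\chi_\infty Dz\in\bL_2$. Whenever these
two inclusions hold,
$\|\chi_\infty z(t)\|_2\leq C\|\chi_\infty z(0)\|_2$ with $C$ independent
of $z$.

{\rm(ii)} There are regular $a_n$, satisfying Assumption \ref{ass} with
the same $K$, such that $a_n\to a$ in $L_{q,\rm loc}(\bR^{d+1})$ for all
$q<\infty$.

{\rm(iii)} For any $u(0)\in L_2(\bR^d)$ and $F\in\bL_2$, equation
\eqref{eq} has a unique finite energy solution, and
\begin{equation}\label{energy}
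\|u(t)\|_2^2+\int_0^t\|Du\|_2^2\,ds\leq\|u(0)\|_2^2+\|F\|_{\bL_2}^2 .
\end{equation}
Let $u_n$ be the classical solutions for $a_n$ and for smooth compactly
supported data converging to $u(0)$ in $L_2$ and to $F$ in $\bL_2$. Then
$Du_n\to Du$ weakly in $\bL_2$, and $u_n(t)\to u(t)$ weakly in $L_2$ for
every $t$.
\end{lemma}

Proof. (i) Take $\chi\in C_0^\infty(B_2)$ with $0\leq\chi\leq1$ and
$\chi=1$ on $B_1$. For $R\geq1$ the functions
$\chi_R=\chi_\infty\chi(\cdot/R)$ satisfy
$|D\chi_R|\leq N\chi_\infty/(1+|x|)$. Use them in Lemma \ref{lem:en} and
let $R\to\infty$. With $g=|a|/(1+|x|)$ we get
$$
\|\chi_\infty z(t)\|_2^2+\int_0^t\|\chi_\infty Dz\|_2^2\,ds
\leq\|\chi_\infty z(0)\|_2^2+N\int_0^t\|g\chi_\infty z\|_2^2\,ds .
$$
The $L_{2d}$-norms of $g(t)$ over unit cubes are uniformly bounded. So the
right-hand side is finite if $z$ is bounded. In general, \eqref{GN} gives
$$
N\|g\chi_\infty z\|_2^2\leq\|\chi_\infty Dz\|_2^2+C\|\chi_\infty z\|_2^2,
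$$
and we conclude by Gronwall's inequality.

(ii) For $n\geq d$ let $\Pi_n$ be the nearest point projection onto the
closed convex set of matrices $m$ such that $|m|\leq n$ and
$m\xi\cdot\xi\geq|\xi|^2$ for all $\xi$. Since $\Pi_n$ does not increase
distances, $\Pi_na$ satisfies Assumption \ref{ass} with the same $K$, and
$|\Pi_na-I|\leq|a-I|$. Also $\Pi_na=a$ where $|a|\leq n$. It remains to
mollify $\Pi_na$ in $(t,x)$ at a sufficiently small scale.

(iii) Uniqueness follows from (i). The functions $u_n$ satisfy
\eqref{energy} with their own data. Along a subsequence, $u_n$ and $Du_n$
converge weakly in $\bL_2$. Then the right-hand sides of \eqref{weak}
converge for every $t$, so that $u_n(t)$ converges weakly for every $t$.
The limit is a finite energy solution and satisfies \eqref{energy}. By
uniqueness, the whole sequence converges. \qed

\medskip
A bound on $[\,\cdot\,]_\alpha$ is preserved under weak convergence in
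$L_{2,\rm loc}$, and the initial value can be approximated without
increasing its supremum norm. Therefore Lemmas \ref{lem:smooth} and
\ref{lem:cauchy} show that \eqref{nash} and \eqref{nash2} hold for all
finite energy solutions of $\partial_tu=\Div(aDu)$.

\medskip
{\bf Proof of Theorem \ref{thm:nash}}. Let $w_R$ be the finite energy
solution with initial value $u(0)I_{B_R}$. Then
$[w_R(t)]_\alpha\leq3t^{-\alpha/2}\|u(0)\|_\infty$. By Lemma
\ref{lem:cauchy} (i) applied to $u-w_R$, we have $w_R(t)\to u(t)$ in
$L_{2,\rm loc}$ as $R\to\infty$. \qed

\medskip
{\bf Proof of Theorem \ref{thm:local}}. By translation and scaling, it
suffices to take a solution in $[0,2]\times B_2$ and prove the assertion
in $[1,2]\times B_{1/8}$. Here the constants $C$ may depend on $u$, $a$,
and $\beta$. By Lemma \ref{lem:en} and \eqref{GN},
$\|u(t)\|_{L_2(B_1)}\leq C$ for all $t$.

Fix $t\in[1,2]$ and $\sigma\in(0,1]$. Let $w$ be the finite energy
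solution on $[t-\sigma,t]$ with $w(t-\sigma)=u(t-\sigma)I_{B_1}$. By
\eqref{nash2},
$$
[w(t)]_\alpha\leq C\sigma^{-\alpha/2-d/4}.
$$
The difference $z=u-w$ is a solution in $[t-\sigma,t]\times B_1$ with zero
initial value. Put
$$
E(r)=\sup_{s\in[t-\sigma,t]}\int_{B_r}z^2(s)\,dx
+\int_{t-\sigma}^t\int_{B_r}|Dz|^2\,dxds .
$$
By \eqref{energy}, $E(1)\leq C$. For $1/2\leq r<r'\leq1$, Lemma
\ref{lem:en} and \eqref{GN} give
$$
E(r)\leq\frac C{(r'-r)^2}\int_{t-\sigma}^t
\|z\|_{L_2(B_{r'})}\|z\|_{W^1_2(B_{r'})}\,ds
\leq\frac{C\sigma^{1/2}}{(r'-r)^2}E(r').
$$
After $m$ equal steps we get $E(1/2)\leq C_m\sigma^{m/2}$.

Consequently, for $x\in B_{1/4}$ and $r\leq1/4$,
$$
\Big(r^{-d}\int_{B_r(x)}|u(t,y)-w(t,x)|^2\,dy\Big)^{1/2}
\leq Cr^\alpha\sigma^{-\alpha/2-d/4}+C_mr^{-d/2}\sigma^{m/4}.
$$
Take $\sigma=r^\nu$, where $\nu(\alpha/2+d/4)=\alpha-\beta$, and then take
$m$ with $\nu m/4\geq\beta+d/2$. The right-hand side becomes at most
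$Cr^\beta$. By Campanato's criterion, the functions $u(t)$, $t\in[1,2]$,
are bounded in $C^\beta(B_{3/16})$.

Finally, let $x\in B_{1/8}$, $r\leq1/16$, and $s,t\in[1,2]$. We have
$|u(t,x)-u^{(r)}(t,x)|\leq Cr^\beta$, and \eqref{weak} gives
$$
|u^{(r)}(t,x)-u^{(r)}(s,x)|\leq Cr^{-d-1}|t-s|^{1/2}.
$$
The choice $r=|t-s|^{1/(2d+4)}/16$ yields the H\"older continuity in $t$.
\qed

\section{Proof of Theorem \protect\ref{thm:Lp}}\label{sec:Lp}

We follow the plan of Section \ref{sec:sch}, with the next lemma in place
of the maximum principle. The lemma puts no restriction on the oscillation
of the coefficients.

We need the Hopf--Dunford--Schwartz theorem \cite[Section VIII.7]{DS}. It
says that, if $S_s$ is a strongly continuous semigroup on an $L_1$-space
that contracts both the $L_1$- and the $L_\infty$-norm, then the function
$W^\star=\sup_{s>0}|s^{-1}\int_0^sS_\sigma W\,d\sigma|$ satisfies
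$\|W^\star\|_{L_q}\leq N(q)\|W\|_{L_q}$ for $q\in(1,\infty)$.

\begin{lemma}\label{lem:res}
Let $p>2$, and let $c$ be a regular matrix with
$c\xi\cdot\xi\geq|\xi|^2/2$. Let $\lambda_i>0$. Let $v_i$, $g_i$, $G_i$ be
smooth on $[0,T]\times\bR^d$ and Schwartz in $x$ uniformly in $t$. Assume
that $v_i(0)=0$ and, for each $i$,
$$
\partial_tv_i-\Div(cDv_i)+\lambda_iv_i=\lambda_i^{1/2}g_i+\Div G_i .
$$
Then
$$
\Big\|\Big(\sum_i\lambda_i|v_i|^2\Big)^{1/2}\Big\|_{\bL_p}\leq
N(p)\Big\|\Big(\sum_i(|g_i|^2+|G_i|^2)\Big)^{1/2}\Big\|_{\bL_p}.
$$
\end{lemma}

Proof. By separating real and imaginary parts we may assume that all the
functions are real. Let $r$ be the exponent conjugate to $p/2$, and fix
$\theta\in(1/r,1)$. Put
$$
\cL=\partial_t-\Div(cD\,\cdot),\qquad \cL^*=-\partial_t-\Div(c^*D\,\cdot).
$$
Take a nonnegative $W\in C_0^\infty((0,T)\times\bR^d)$, and drop the index
$i$ for the moment. Let $h\geq0$ solve $(\cL^*+\lambda)h=\lambda W$ with
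$h(T)=0$.

For $\delta>0$ put $\psi=(h+\delta)^\theta$. Then
$$
\cL^*\psi=\lambda\theta(h+\delta)^{\theta-1}(W-h)
+\theta(1-\theta)(h+\delta)^{\theta-2}cDh\cdot Dh .
$$
By concavity, the first term is at least $\lambda(W^\theta-\psi)$. Hence,
with $\nu=(1-\theta)/(2\theta)$,
\begin{equation}\label{psi}
(\cL^*+\lambda)\psi\geq\lambda W^\theta+\nu|D\psi|^2/\psi .
\end{equation}
On the other hand,
\begin{align*}
(\cL+\lambda)v^2&=2v(\lambda^{1/2}g+\Div G)-\lambda v^2-2cDv\cdot Dv\\
&\leq g^2+|G|^2+2\Div(vG).
\end{align*}
Multiply this by $\psi$ and integrate by parts over $(0,T)\times\bR^d$.
The boundary term at $t=T$ is nonnegative and can be dropped. Use
\eqref{psi} and
$$
2|v||G||D\psi|\leq\nu v^2|D\psi|^2/\psi+\nu^{-1}|G|^2\psi,
$$
and then let $\delta\downarrow0$. The result is
\begin{equation}\label{wt}
\int_0^T\!\int\lambda v^2W^\theta\,dxdt
\leq(1+\nu^{-1})\int_0^T\!\int(g^2+|G|^2)h^\theta\,dxdt .
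\end{equation}

For $t+s<T$ let $(S_sW)(t)$ be the value at time $t$ of the solution of
$\cL^*y=0$ with $y(t+s)=W(t+s)$. For $t+s\geq T$ put $(S_sW)(t)=0$. This
defines a strongly continuous positive semigroup on $\bL_1$ that contracts
$\bL_1$ and $\bL_\infty$. By Duhamel's formula,
$$
h=\lambda\int_0^\infty e^{-\lambda s}S_sW\,ds
=\lambda^2\int_0^\infty e^{-\lambda s}\int_0^sS_\sigma W\,d\sigma ds
\leq W^\star,
$$
and this bound does not depend on $\lambda$. Since $\theta r>1$, we have
$\|(W^\star)^\theta\|_{\bL_r}\leq N(p)\|W^\theta\|_{\bL_r}$. Now sum
\eqref{wt} over $i$ and apply H\"older's inequality. The functions
$W^\theta$ are dense among the nonnegative elements of $\bL_r$, so the
assertion follows by duality. \qed

\medskip
We also use two standard results (see \cite{Gr}). The first is the
boundedness of $\cM$ on $L_p(\bR^d,\ell_2)$, $1<p<\infty$, from \cite{FS}.
The second is the commutator theorem of \cite{CRW}. Let $\cT$ be a Fourier
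multiplier with symbol bounded by $A$, whose kernel $k$ satisfies
$|k(x)|+|x||Dk(x)|\leq A|x|^{-d}$. Then
$[\cT,a]g:=\cT(ag)-a\cT g$ satisfies
\begin{equation}\label{crw}
\|[\cT,a]g\|_p\leq N(d,p)A[a]_{BMO}\|g\|_p .
\end{equation}

\medskip
{\bf Proof of Theorem \ref{thm:Lp}}. By Lemma \ref{lem:cauchy} we may
assume that $a$ is regular. In (i) and (ii) we may also assume that
$F\in C_0^\infty((0,T)\times\bR^d)$, so that $u$ is Schwartz in $x$.

(i) For $p=2$, estimate \eqref{Lp} holds with constant one by
\eqref{energy}. Let $p>2$. In the notation of Section \ref{sec:sch}, put
$v_{jk}=P_{jk}u$ and
$$
U=\Big\|\Big(\sum_{j,k}\lambda_{jk}|v_{jk}|^2\Big)^{1/2}\Big\|_{\bL_p}.
$$
By $N_\gamma$ we denote constants depending only on $d$, $p$, and
$\gamma$. By the Littlewood--Paley theorem,
$$
N_\gamma^{-1}\|Du\|_{\bL_p}\leq U\leq N_\gamma\|Du\|_{\bL_p}<\infty .
$$
The functions $v_{jk}$ satisfy the equations of Lemma \ref{lem:res} with
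$c=a-I/2$ and
$$
g_{jk}=\lambda_{jk}^{-1/2}(\lambda_{jk}v_{jk}+\tfrac12\Delta v_{jk}),
\qquad G_{jk}=P_{jk}F+[P_{jk},a]Du .
$$
By Lemma \ref{lem:freq} and the vector-valued maximal inequality,
$$
\Big\|\Big(\sum_{j,k}|g_{jk}|^2\Big)^{1/2}\Big\|_{\bL_p}
\leq N(d,p)\gamma U .
$$
All finite sums $\sum\pm P_{jk}$ are bounded on $L_p$ by $N_\gamma$ and
satisfy the assumptions of \eqref{crw} with $A=N_\gamma$. Averaging over
the signs by Khintchine's inequality, we get
$$
\Big\|\Big(\sum_{j,k}|G_{jk}|^2\Big)^{1/2}\Big\|_{\bL_p}
\leq N_\gamma(\|F\|_{\bL_p}+K\|Du\|_{\bL_p}).
$$
Thus Lemma \ref{lem:res} gives
$$
U\leq N(d,p)\gamma U+N_\gamma\|F\|_{\bL_p}+N_\gamma KU .
$$
First choose $\gamma$ with $N(d,p)\gamma\leq1/4$, and then require that
$N_\gamma K\leq1/4$. This proves \eqref{Lp} for $p>2$.

For $p<2$, take $F'\in C_0^\infty((0,T)\times\bR^d)$ and solve
$-\partial_tu'=\Div(a^*Du'+F')$ with $u'(T)=0$. Then
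$$
\int_0^T\!\int F'\cdot Du\,dxdt=\int_0^T\!\int F\cdot Du'\,dxdt,
$$
and \eqref{Lp} follows from the estimate for $u'$ with the conjugate
exponent.

(ii) Choose an integer $n$ with $1\leq n\leq N(d)(1+K)$ such that
$K/(n+1)$ is below the thresholds in (i) for the exponents $4$ and $4/3$.
Let $\cT$ be the map $F\mapsto Du$ for the matrix $a+nI$. The change of
time $t\to(n+1)t$ turns this matrix into $(a+nI)/(n+1)$, which satisfies
Assumption \ref{ass} with $K/(n+1)$. Hence the norm of $(n+1)\cT$ is at
most one in $\bL_2$, and at most $N_2=N_2(d)$ in $\bL_4$ and $\bL_{4/3}$.
If $c(d)$ is small enough, the Riesz--Thorin theorem gives
$$
(n+1)\|\cT\|_{\bL_p\to\bL_p}\leq N_2^{4|1/p-1/2|}\leq1+\frac1{2n}.
$$
The solution for the matrix $a$ satisfies $Du=\cT(F-nDu)$. Therefore,
$$
(n+1)\|Du\|_{\bL_p}\leq\tfrac32\|F\|_{\bL_p}+(n+\tfrac12)\|Du\|_{\bL_p},
$$
which is the required estimate.

(iii) Let $f=\partial_tu-a^{ij}D_{ij}u$, and let
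$R_i=D_i(-\Delta)^{-1/2}$ be the Riesz transforms. Since $R_kD_i=R_iD_k$,
we have
\begin{align*}
e_k:={}&R_k(a^{ij}D_{ij}u)-R_i(a^{ij}D_{kj}u)\\
={}&[R_k,a^{ij}]D_{ij}u-[R_i,a^{ij}]D_{kj}u .
\end{align*}
So $e_k\in\bL_2$, and $\|e_k\|_{\bL_p}\leq NK\|D^2u\|_{\bL_p}$ by
\eqref{crw}. Since $(-\Delta)^{1/2}=-D_lR_l$, the function $D_ku$ is the
finite energy solution of \eqref{eq} with zero initial value and
$F^l=\delta^{kl}f-R_le_k$. By (i),
$$
\|D^2u\|_{\bL_p}\leq N(d,p)(\|f\|_{\bL_p}+K\|D^2u\|_{\bL_p}).
$$
After decreasing $\varepsilon(d,p)$ if necessary, we absorb the last term.
\qed

\section{Possible extensions}\label{sec:ext}

Three questions are left open. First, our constants depend on $d$. For
$K=0$, Theorems \ref{thm:sch} and \ref{thm:Lp} give an analytic proof that
the constants do not depend on the size of $a$, but they do not recover
the independence of the dimension proved in \cite{KP}.

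Second, we bound the mean oscillation for each $t$, whereas for bounded
coefficients it suffices to bound its averages over parabolic cylinders
\cite{Kr}. We do not know what should replace these cylinders when there
is no upper bound on $a$.

Third, it is natural to ask whether the Krylov--Safonov H\"older estimate
for nondivergence equations holds under Assumption \ref{ass} with
arbitrary $K$. The proof of Lemma \ref{lem:ent} uses the divergence
structure, and we have no substitute for it.

\end{document}
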